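\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{propo}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\title[The $7/2$ law in every dimension]{The $7/2$ law for the adhesion model and kicked Burgers turbulence in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

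\begin{document}

\begin{abstract}
We consider potential solutions to the inviscid Burgers equation on the $d$-dimensional torus. For smooth Gaussian initial data we prove that the probability density of the mass density has a tail asymptotic to $Cr^{-7/2}$, in every dimension. This was predicted by Frisch, Bec and Villone. We prove the same law for the divergence of the velocity in the stationary regime produced by periodically repeated Gaussian kicks. The stationary case rests on moment bounds for a matrix affine recursion along the minimizers of the action.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns a question from the statistical theory of compressible flow: how likely is a very strong compression at a point that does not lie on a shock? We answer it for the inviscid Burgers equation
\begin{equation}\label{burgers}
\partial_t u+(u\cdot\nabla)u=0,\qquad u=\nabla\varphi,\qquad x\in\R^d/\Z^d,
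\end{equation}
with random initial data or random impulsive forcing. The precise statement is Theorem \ref{main}.

The viscosity solution with initial potential $f$ is $\varphi(\cdot,t)=S_tf$, where
\[
S_tf(x)=\min_{a\in\R^d}\Big\{f(a)+\frac{|x-a|^2}{2t}\Big\}.
\]
Matter that is initially uniform has density $\rho=\det(I-t\nabla u)$ away from the shocks. When $f$ is a Gaussian field $F$, this is the adhesion model of cosmology \cite{GSS}. If an independent copy of $F$ is added to the potential at each integer time, one obtains kicked Burgers turbulence \cite{BFK,IK}. In the stationary regime, the potential just before a kick satisfies, modulo constants, the fixed point equation
\begin{equation}\label{fixed}
\psi\stackrel{d}{=}S_1(\psi+F),\qquad \psi\text{ and }F\text{ independent}.
\end{equation}

For the forced equation in dimension one, E, Khanin, Mazel and Sinai \cite{EKMS1} predicted that the probability density of $u_x$ at $-r$ decays like $r^{-7/2}$. Other exponents were proposed in \cite{Pol,GK}. The value $7/2$ was derived in \cite{EVE} from assumptions on the structure of shocks, and it was obtained for the unforced and the kicked one-dimensional equations in \cite{BF,BFK}. Frisch, Bec and Villone \cite{FBV} predicted the same exponent for $\rho$ in the multidimensional adhesion model, where large densities occur near the edges of shock surfaces. A survey is given in \cite{BK}.

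These derivations identify the local mechanism, which we use too. If the second derivative at a global minimum is $\eps$ in some direction, then the third derivative in that direction is $O(\sqrt\eps)$. The same observation underlies the $\omega^4$ law for soft modes in disordered media \cite{GC}. The constant in $O(\sqrt\eps)$ is the square root of a fourth derivative, so a proof has to show that this quantity exists and is integrable. For a solution to \eqref{fixed} neither property is clear, since $\psi$ has shocks and depends on infinitely many kicks. Stationary solutions were constructed in \cite{EKMS2} for $d=1$ and in \cite{IK} for all $d$. Khanin and Zhang \cite{KZ} proved hyperbolicity of the global minimizer and smoothness in its neighborhood. These almost sure results do not supply the moment bound that is needed here.

We will prove that for every $d$, in the adhesion model as well as in the stationary regime, $\rho$ and $\dv u$ have probability densities satisfying
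\begin{equation}\label{law}
p_\rho(r)\sim C_\rho\, r^{-7/2},\qquad p_{\dv u}(-r)\sim C_{\dv}\,r^{-7/2},\qquad r\to\infty,
\end{equation}
with constants in $(0,\infty)$. To our knowledge, neither case has been proved before for any $d\geq2$. We do not treat forcing that is white in time.

\subsection{Organization of the paper}
Section \ref{sec:general} contains the assumptions and a formula for the law of the kicks as seen from a minimizer.

In Section \ref{sec:small} we define regular potentials. We show that one kick applied to a regular potential produces the exponent $7/2$ (Theorem \ref{onestep}).

In Section \ref{sec:affine} we study a matrix affine recursion and use it to control the dependence of a minimizer on its endpoint.

In Section \ref{sec:regular} we prove that the solution to \eqref{fixed} is regular (Theorem \ref{regular}).

Section \ref{sec:appl} combines these results into a proof of \eqref{law}.

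\section{General results on the kicked Burgers equation}\label{sec:general}

Periodic means $\Z^d$-periodic. Potentials that differ by a constant are identified. We write $|\cdot|$ for Euclidean norms and $\|\cdot\|$ for operator norms. A function is twice differentiable at a point if it has a second order Taylor expansion there. By a \emph{random potential} we mean a random periodic function $\psi$ with a translation invariant law, such that $\psi(x)-c|x|^2/2$ is concave for a deterministic $c$. By Alexandrov's theorem \cite[Ch. 6]{EG}, it is a.s. twice differentiable at any given point.

\begin{defin}\label{kick}
A \emph{kick} is a random function
\[
F(x)=\sum_{k\in\Z^d\setminus\{0\}}\sigma_k\big(\xi_k\cos 2\pi k\cdot x+\xi_k'\sin2\pi k\cdot x\big),
\]
where the $\xi_k,\xi'_k$ are independent standard normal variables, the numbers $\sigma_k\geq0$ decay faster than any power of $|k|$, and $\sigma_k>0$ whenever $\max_i|k_i|\leq2$.
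\end{defin}

Finitely many modes are allowed. The law of $F$ is translation invariant. By Fernique's theorem,
\[
K(F)=2+\sum_{i=1}^5\sup_x\|\nabla^iF(x)\|
\]
has all exponential moments. The Cameron--Martin space of $F$ contains all trigonometric polynomials of degree at most 2 in each variable, in particular
\[
\eta(x)=\sum_{i=1}^d(1-\cos2\pi x_i),\qquad \widehat\eta(x)=\sum_{i=1}^d(1-\cos2\pi x_i)^2 .
\]
Such polynomials realize every Taylor polynomial of degree 4 at the origin. For $d=1$ this follows from the Vandermonde determinant, and for $d>1$ one takes products. Hence $(\nabla F(0),\nabla^2F(0),\nabla^3F(0))$ is a nondegenerate Gaussian vector in the space of triples of symmetric tensors.

We will use the following standard decomposition. If $f\ne0$ belongs to the Cameron--Martin space of a centered Gaussian function $G$, then $G=G'+\xi f$, where $\xi$ is a nondegenerate centered normal variable independent of $G'$.

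The next lemma is of a well known type (cf. \cite{IK}). We include the short argument.

\begin{lemma}\label{exist}
Equation \eqref{fixed} has a unique solution in law among random continuous periodic functions. This solution is a random potential, and $\psi(x)-|x|^2/2$ is concave.
\end{lemma}

\begin{proof}
The operator $S_1$ takes values in the set of periodic $f$ with $f-|x|^2/2$ concave. This set is compact in the norm $\osc f=\max f-\min f$, and $f\mapsto S_1(f+F)$ does not increase distances in this norm. The Krylov--Bogolyubov argument gives a solution.

We have $S_1^m=S_m$ and $\osc S_mf\leq d/(8m)$. Thus, after $m$ consecutive kicks of oscillation at most $m^{-2}$, every potential has oscillation at most $(1+d/8)/m$. Such runs occur a.s. for every $m$. So the distance between two evolutions driven by the same kicks tends to 0. This proves uniqueness, and uniqueness implies translation invariance.
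\end{proof}

\begin{lemma}\label{riccati}
Let $f$ be continuous and periodic. Suppose that the minimum defining $S_1f(x)$ is attained only at $a$, that $f$ is twice differentiable at $a$, and that $H=I+\nabla^2f(a)$ is positive definite. Then $\nabla^2S_1f(x)=I-H^{-1}$.
\end{lemma}

\begin{proof}
The minimizers for $x+y$ converge to $a$ as $y\to0$. Hence, up to a function affine in $y$, the value $S_1f(x+y)$ is the minimum over small $v$ of
$\frac12|y|^2-y\cdot v+\frac12v\cdot Hv+o(|v|^2)$.
This minimum equals $\frac12y\cdot(I-H^{-1})y+o(|y|^2)$.
\end{proof}

Let $\psi$ be a random potential and let $F_1,\dots,F_n$ be copies of $F$, all independent. We number the kicks backwards in time. The action of a path $\gamma=(\gamma_0,\dots,\gamma_n)$ in $\R^d$ is
\begin{equation}\label{action}
\sum_{j=1}^n\Big(\tfrac12|\gamma_{j-1}-\gamma_j|^2+F_j(\gamma_j)\Big)+\psi(\gamma_n).
\end{equation}
A \emph{minimizer from $x$} is a path that minimizes the action subject to $\gamma_0=x$.

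Put $\wt f(v)=f(v)-f(0)-\nabla f(0)\cdot v$. For data $\omega=(F_1,\dots,F_n,\psi)$ with $\psi$ twice differentiable at 0, and for $v=(v_0,\dots,v_n)$, define
\begin{align*}
\cE_n(v)&=\sum_{j=1}^n\Big(\tfrac12|v_{j-1}-v_j|^2+\wt F_j(v_j)\Big)+\wt\psi(v_n),\\
Q_n(v)&=\sum_{j=1}^n\Big(|v_{j-1}-v_j|^2+v_j\cdot\nabla^2F_j(0)v_j\Big)+v_n\cdot\nabla^2\psi(0)v_n.
\end{align*}
Let $\bQ_n$ be the $nd\times nd$ matrix of $Q_n$ restricted to $\{v_0=0\}$. Let $\cM_n$ be the set of those data for which $\cE_n\geq0$ on $\{v_0=0\}$. On $\cM_n$ we have $\bQ_n\geq0$.

\begin{propo}\label{palm}
The minimizer $\gamma$ from $0$ is a.s. unique. The recentered data
\[
\omega^*=\big(F_1(\gamma_1+\cdot),\dots,F_n(\gamma_n+\cdot),\psi(\gamma_n+\cdot)\big)
\]
a.s. belong to $\cM_n$ and satisfy $\bQ_n(\omega^*)>0$. For every measurable $\Theta\geq0$,
\begin{equation}\label{palmeq}
\E[\Theta(\omega^*)]=\E\big[\Theta(\omega)\det\bQ_n(\omega)\,\1_{\cM_n}(\omega)\big].
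\end{equation}
\end{propo}

\begin{proof}
Fix a realization. Let $A$ be the closed set of points $\gamma_n$, where $\gamma$ ranges over all minimizers from all points. At each $a\in A$, the function $\psi$ is touched from below by a paraboloid, by minimality, and from above by a paraboloid, by semiconcavity. The openings are bounded uniformly in $a$. So $\psi$ is differentiable on $A$. For $a,b\in A$, the two tangent planes differ by $O(|a-b|^2)$ on the ball of radius $|a-b|$ around $a$. Therefore $\nabla\psi$ is Lipschitz on $A$.

A minimizer with $\gamma_n=a$ satisfies
\begin{equation}\label{EL}
\gamma_{n-1}=a+\nabla(\psi+F_n)(a),\qquad \gamma_{j-1}=2\gamma_j-\gamma_{j+1}+\nabla F_j(\gamma_j),\quad 1\le j<n.
\end{equation}
These equations define a path $\gamma(a)$ whenever $\nabla\psi(a)$ exists. The map $a\mapsto\gamma_0(a)$ is Lipschitz from $A$ onto $\R^d$, and it commutes with integer translations. If the minimal action is differentiable at $x$, its gradient is $x-\gamma_1$, and then \eqref{EL} determines $\gamma$. Thus almost every $x$ has exactly one preimage in $A$.

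By Alexandrov's theorem, the derivative of this map at almost every $a\in A$ is the matrix $Y_0$ given by $Y_n=I$ and
\[
Y_{n-1}=I+\nabla^2(\psi+F_n)(a),\qquad Y_{j-1}=(2I+\nabla^2F_j(\gamma_j))Y_j-Y_{j+1}.
\]
Let $\omega^a$ be the data recentered along $\gamma(a)$. The matrix $\bQ_n(\omega^a)$ is block tridiagonal. If the $Y_j$ are invertible, its successive Schur complements, starting from the last block, are $Y_{j-1}Y_j^{-1}$. Hence $\det Y_0=\det\bQ_n(\omega^a)$. This is a polynomial identity in the Hessians, so it holds without the invertibility assumption.

For almost every $a$, the conditions $a\in A$ and $\omega^a\in\cM_n$ are equivalent. Let $\omega^*(x)$ be the data recentered along the minimizer from $x$. The area formula \cite[Ch. 3]{EG} gives
\[
\int_{[0,1)^d}\Theta(\omega^*(x))\,dx=\int_{[0,1)^d}\Theta(\omega^a)\det\bQ_n(\omega^a)\1_{\cM_n}(\omega^a)\,da .
\]
By translation invariance, neither the probability of uniqueness at $x$ nor the law of $\omega^*(x)$ depends on $x$. For fixed $a$, the point $\gamma_j(a)$ is a function of $\psi,F_n,\dots,F_{j+1}$ only, so $\omega^a$ has the law of $\omega$. Taking expectations proves \eqref{palmeq}. The remaining claims follow by choosing indicator functions for $\Theta$.
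\end{proof}

\section{Small eigenvalues at the global minimum}\label{sec:small}

\begin{defin}\label{defreg}
A random potential $\psi$ is \emph{regular} if the following two conditions hold.

(i) Almost surely there is a polynomial $P$ of degree at most 4 such that $\psi(x)=P(x)+o(|x|^4)$ as $x\to0$.

(ii) Let $P_3$ be the part of $P$ of degree at most 3. There is a random variable $D\geq0$ such that, a.s., $\psi(x)\leq P_3(x)+D|x|^4$ for all $x\in\R^d$, and
\[
\E\Big[\frac{D^{1/2}}{1+\|\nabla^2\psi(0)\|}\Big]<\infty.
\]
\end{defin}

Derivatives of $\psi$ at 0 will mean those of $P$. We take the smallest possible $D$, which is a function of $\psi$.

\begin{thm}\label{onestep}
Let $\psi$ be regular and independent of the kick $F$. Let $H$ be the Hessian of
\[
\Phi(a)=\tfrac12|a|^2+\psi(a)+F(a)
\]
at its global minimum. Then $1/\det H$ and $\tr H^{-1}$ have densities $p_1$ and $p_2$ such that
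\[
\lim_{r\to\infty}r^{7/2}p_i(r)=C_i\in(0,\infty),\qquad i=1,2.
\]
The constants are given in \eqref{constants}.
\end{thm}

We prepare the proof with two lemmas, the first of them deterministic. Fix a unit vector $e$ and a positive definite operator $B$ on $e^\perp$, extended by $Be=0$. Write $a=se+y$ with $y\perp e$.

Suppose that $\Phi_0$ is continuous, tends to $\infty$ at infinity, and has a fourth order Taylor expansion at 0, with
\[
\Phi_0(0)=0,\qquad\nabla\Phi_0(0)=0,\qquad\nabla^2\Phi_0(0)=B,\qquad\partial_e^3\Phi_0(0)=0.
\]
With $N=s^4+|y|^2$, we then have, for some $b\in e^\perp$ and $q_0\in\R$,
\[
\Phi_0(a)=\tfrac12y\cdot By+\tfrac12s^2\,b\cdot y+\tfrac1{24}q_0s^4+o(N),\qquad a\to0.
\]
Define
\begin{equation}\label{defq}
q=q_0-3\,b\cdot B^{-1}b.
\end{equation}

\begin{lemma}\label{local}
Let $f_2,f_3$ be bounded functions with $f_2=s^2/2+O(|a|^4)$ and $f_3=s^3/6+O(|a|^4)$. Fix $z\in\R$ and set $\Phi_\eps=\Phi_0+\eps f_2+\sqrt\eps\,zf_3$.

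(i) If $\Phi_0>0$ outside the origin and $z^2<3q$, then $\Phi_\eps\geq0$ for all small $\eps>0$.

(ii) If $\Phi_0$ takes a negative value, or if $z^2>3q$, then $\Phi_\eps$ takes a negative value for all small $\eps>0$.
\end{lemma}

\begin{proof}
Let $\bar y=y+\frac12s^2B^{-1}b$. Completing the square gives, near the origin,
\begin{equation}\label{normal}
\Phi_\eps(a)=\tfrac12\bar y\cdot B\bar y+s^2\Big(\frac\eps2+\frac{\sqrt\eps\,zs}6+\frac{qs^2}{24}\Big)+o(N)+O(\sqrt\eps N),
\end{equation}
where the term $o(N)$ does not depend on $\eps$.

If $z^2<3q$, the bracket is a positive definite form in $(\sqrt\eps,s)$. The first two terms in \eqref{normal} then add up to at least $cN$. So $\Phi_\eps\geq0$ in a fixed neighborhood of 0, for small $\eps$. Outside this neighborhood $\Phi_0$ has a positive lower bound and $\Phi_\eps\to\Phi_0$ uniformly. This proves (i).

If $z^2>3q$, choose $\sigma$ with $1/2+z\sigma/6+q\sigma^2/24<0$. At the point where $s=\sigma\sqrt\eps$ and $\bar y=0$, formula \eqref{normal} gives $\Phi_\eps=-c\eps^2+o(\eps^2)$ with $c>0$. The other case of (ii) is immediate.
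\end{proof}

We return to the random function $\Phi$. Let $Y=(\nabla F(0),\nabla^2F(0),\nabla^3F(0))$ and let $\nu$ be its Gaussian density. By Gaussian regression, $F=\mathcal LY+F^0$. Here $\mathcal L$ is a deterministic linear map into smooth periodic functions, and $F^0$ is independent of $Y$ and has vanishing derivatives of orders $1,2,3$ at 0. We normalize these functions to vanish at 0.

Given $(\psi,F^0)$, we replace $Y$ by the variables
\[
(p,h,T)=(\nabla\Phi(0),\nabla^2\Phi(0),\nabla^3\Phi(0))=Y+(\nabla\psi(0),I+\Xi,\nabla^3\psi(0)),
\]
where $\Xi=\nabla^2\psi(0)$. For $n=1$ the set $\cM_1$ is $\{\wt\Phi\geq0\}$. By Proposition \ref{palm}, $H$ has the density $m(h)\det h$ on positive definite matrices, where
\[
m(h)=\E\iint\nu(Y)\,\1\{\wt\Phi\geq0\}\,dp\,dT
\]
and the expectation is over $(\psi,F^0)$.

Decompose $T=T'+T(e,e,e)e^{\otimes3}$. This is an orthogonal decomposition, with $T'(e,e,e)=0$. Let $\Phi_0$ and $Y^0$ be $\wt\Phi$ and $Y$ evaluated at $(p,h,T)=(p,B,T')$. Let $q$ be as in \eqref{defq}, and put
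\begin{equation}\label{defm0}
m_0(e,B)=\E\iint\nu(Y^0)\,2\sqrt{3q_+}\;\1\{\Phi_0\geq0\}\,dp\,dT'.
\end{equation}

\begin{lemma}\label{sqrt}
There are $c,C\in(0,\infty)$ such that for all $e$, all $B>0$ and all $\eps>0$,
\[
\eps^{-1/2}m(\eps\, e\otimes e+B)\leq C\exp(-c|B|^2).
\]
As $\eps\to0$, the left hand side converges to $m_0(e,B)$, and $m_0(e,B)>0$.
\end{lemma}

\begin{proof}
Let $h=\eps\,e\otimes e+B$ and substitute $T(e,e,e)=\sqrt\eps z$. Then $\wt\Phi$ is the function $\Phi_\eps$ of Lemma \ref{local}, with $f_2=\mathcal L(0,e\otimes e,0)$ and $f_3=\mathcal L(0,0,e^{\otimes3})$. Thus
\begin{equation}\label{scaled}
\eps^{-1/2}m(h)=\E\iiint\nu(Y)\1\{\Phi_\eps\geq0\}\,dp\,dT'\,dz.
\end{equation}

\emph{Domination.} Let $\Lambda=D+K(F^0)$. By Definition \ref{defreg} (ii),
\[
\Phi_\eps(se)\leq \eps s^2/2+\sqrt\eps\,zs^3/6+C(\Lambda+|Y|)s^4,\qquad s\in\R.
\]
If $\Phi_\eps\geq0$, the discriminant of the quadratic factor is nonpositive, so $z^2\leq C(\Lambda+|Y|)$.

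We have $h\geq0$ and $\Xi\leq c_0I$ for a constant $c_0$. Taking the trace of $h-I-\Xi$ shows that $|Y|\geq c(|B|+|\Xi|)-C$. Also $|Y|\geq|Y'|$, where $Y'$ consists of $p-\nabla\psi(0)$ and $T'-(\nabla^3\psi(0))'$. Since $\nu(Y)\leq C\exp(-c|Y|^2)$, the integrand in \eqref{scaled} is at most
\[
C\exp\Big(-c|Y'|^2-c|B|^2-c|\Xi|^2-c\,(z^2/C-\Lambda)_+^2\Big).
\]
This does not depend on $\eps$. The expectation of its integral is at most
\[
C\exp(-c|B|^2)\,\E\big[(1+\Lambda)^{1/2}\exp(-c|\Xi|^2)\big],
\]
and the last factor is finite by Definition \ref{defreg} (ii).

\emph{Convergence.} The function $\widehat\eta$ has vanishing derivatives of orders $1,2,3$ at 0, so it belongs to the Cameron--Martin space of $F^0$. Write $F^0=F^1+\zeta\widehat\eta$, with $\zeta$ normal and independent of $F^1$. Fix $\psi,F^1,p,T'$. Since $\widehat\eta>0$ off $\Z^d$, there is at most one $\zeta$ for which $\Phi_0$ is nonnegative and vanishes somewhere off $\Z^d$. For $k\in\Z^d\setminus\{0\}$ we have $\Phi_0(k)=|k|^2/2-p\cdot k$, which is nonzero for almost every $p$.

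Hence, outside a null set, either $\Phi_0$ takes a negative value or it is positive outside the origin. By Lemma \ref{local},
\[
\1\{\Phi_\eps\geq0\}\to\1\{\Phi_0\geq0\}\1\{z^2<3q\}
\]
almost everywhere. Dominated convergence gives the limit \eqref{defm0}.

\emph{Positivity.} Fix $\psi,F^1,T'$, and $p$ with $|p|<1/4$. The number $q$ is an affine function of $\zeta$ with slope $\partial_e^4\widehat\eta(0)>0$. Choose $\zeta_0$ for which $q>0$. For this value, \eqref{normal} with $\eps=0$ shows that $\Phi_0\geq0$ near 0. The function $\Phi_0$ is also positive near the other lattice points and near infinity. These properties persist for $\zeta\geq\zeta_0$. On the remaining compact set, $\widehat\eta$ is bounded away from 0. So $\Phi_0\geq0$ and $q>0$ for all large $\zeta$, and $m_0(e,B)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onestep}]
Almost every positive definite matrix has the form $h=\eps\,e\otimes e+B$, with $\eps>0$ and $B>\eps I$ on $e^\perp$. In these coordinates
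\[
dh=\det(B-\eps I)\,d\eps\,\mu(de,dB).
\]
Here $\mu$ is a constant multiple of surface measure in $e$ times Lebesgue measure on $\{B>0\}$. Determinants and traces involving $B$ are taken on $e^\perp$; for $d=1$ they equal 1 and 0, respectively. So $H$ has the density $\eps^{3/2}R(\eps,e,B)$ with respect to $d\eps\,d\mu$, where
\[
R=\det B\,\det(B-\eps I)\,\eps^{-1/2}m(\eps\,e\otimes e+B)\,\1\{B>\eps I\}.
\]
By Lemma \ref{sqrt}, $R\leq C(\det B)^2\exp(-c|B|^2)$, and $R\to(\det B)^2m_0$ as $\eps\to0$.

For $1/\det H$ we substitute $\eps=1/(r\det B)$ and obtain
\[
r^{7/2}p_1(r)=\int(\det B)^{-5/2}R\Big(\frac1{r\det B},e,B\Big)\,d\mu.
\]
The function $(\det B)^{-1/2}\exp(-c|B|^2)$ is $\mu$-integrable, as one sees by passing to eigenvalues.

For $\tr H^{-1}$ we substitute $\eps=1/(r-\tr B^{-1})$ and obtain
\[
r^{7/2}p_2(r)=\int_{\{\tr B^{-1}<r\}}(r\eps)^{7/2}R(\eps,e,B)\,d\mu.
\]
Here $r\eps\to1$ for fixed $B$, and $B>\eps I$ implies $r\eps\leq d$.

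Dominated convergence applies to both integrals, and the limits are
\begin{equation}\label{constants}
C_1=\int(\det B)^{-1/2}m_0\,d\mu,\qquad C_2=\int(\det B)^{2}m_0\,d\mu.
\end{equation}
They are positive and finite by Lemma \ref{sqrt}.
\end{proof}

\section{A matrix affine recursion along the minimizer}\label{sec:affine}

In this section and the next, $(\psi_j)_{j\geq0}$ is a stationary sequence of solutions to \eqref{fixed}, numbered backwards in time. Thus
\[
\psi_{j-1}=S_1(\psi_j+F_j),
\]
and $\psi_n,F_1,\dots,F_n$ are independent for every $n$. Then $\psi_0(x)$ is the minimal action \eqref{action} from $x$, with $\psi=\psi_n$.

By Proposition \ref{palm}, the minimizers from 0 for different $n$ are unique, so they form one infinite path $(\gamma_j)_{j\geq0}$. From now on $\cE_n$, $Q_n$, $\bQ_n$, $\wt F_j$ and $\wt\psi_j$ refer to the data recentered along this path. In particular, for every $n\geq1$,
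\begin{equation}\label{value}
\wt\psi_0(x)=\min\{\cE_n(v):v_0=x\}.
\end{equation}

Put
\[
K_j=K(F_j),\qquad \Xi_j=\nabla^2\psi_j(\gamma_j),\qquad H_j=I+\Xi_j+\nabla^2F_j(\gamma_j).
\]
The matrix $H_j$ is the last diagonal block of $\bQ_j$, and $\Xi_j\leq I$. Hence $0<H_j\leq K_jI$. Lemma \ref{riccati} gives $\Xi_{j-1}=I-H_j^{-1}$. Completing squares, from $j=n$ down to $j=1$, we find
\begin{equation}\label{squares}
Q_n(v)=v_0\cdot\Xi_0v_0+\sum_{j=1}^n(v_j-H_j^{-1}v_{j-1})\cdot H_j(v_j-H_j^{-1}v_{j-1}).
\end{equation}

Let $G_n$ be the last diagonal block of $\bQ_n^{-1}$. It is the covariance of $v_n$ under the Gaussian density proportional to $\exp(-Q_n/2)$ on $\{v_0=0\}$. So \eqref{squares} yields the affine recursion
\begin{equation}\label{affine}
G_n=H_n^{-1}G_{n-1}H_n^{-1}+H_n^{-1},\qquad G_0=0.
\end{equation}

The coefficients of \eqref{affine} are not independent. We will bound $G_n$ directly, and deduce from the bound that the products
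\[
J_n=H_n^{-1}\cdots H_1^{-1},\qquad J_0=I,
\]
are small. We will also need a global measure of nondegeneracy,
\[
g_n=\sup\{g\geq0:\ \cE_n(v)\geq g\,\eta(v_n)\text{ whenever }v_0=0\}.
\]

The next proof varies one Gaussian coordinate, in the spirit of Wegner's estimate \cite{Weg}. The randomness of a single kick is also used to obtain nondegenerate minima in \cite{KZ}. The determinant in \eqref{palmeq} gives us an extra power of $\eps$ in the first bound.

\begin{lemma}\label{wegner}
There is $C<\infty$ such that for all $n\geq1$ and $\eps\in(0,1]$,
\[
\P(\|G_n\|>1/\eps)\leq C\eps^2,\qquad \P(g_n<\eps)\leq C\eps.
\]
\end{lemma}

\begin{proof}
Both $G_n$ and $g_n$ are functions of the recentered data, so we may work on the right hand side of \eqref{palmeq}. Write $F_n=F'+\xi\eta$, where $\xi$ is independent of $F'$ and has a centered normal density $\phi$. The variable $\xi$ is a linear combination of finitely many Fourier coefficients of $F_n$, so $|\xi|\leq CK_n$.

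Condition on $F',\psi_n,F_1,\dots,F_{n-1}$. We may assume that for some $\xi$ the data belong to $\cM_n$ and $\bQ_n>0$, since otherwise there is no contribution. The function $\cE_n$ depends on $\xi$ only through the term $\xi\eta(v_n)$. Hence $\cM_n$ corresponds to a half-line $\{\xi\geq\xi_1\}$, on which $g_n=\xi-\xi_1$.

The matrix $\bQ_n$ depends on $\xi$ only through the term $4\pi^2\xi I$ in its last block. So the Schur complement $G_n^{-1}$ has the form $M+4\pi^2\xi I$, and $\det\bQ_n$ is a constant multiple of its determinant. Write the smallest eigenvalue of $M+4\pi^2\xi I$ as $4\pi^2(\xi-\xi_0)$. Then $\xi_0\leq\xi_1$, and both $\det\bQ_n$ and $\det\bQ_n/(\xi-\xi_0)$ are nondecreasing on $(\xi_0,\infty)$.

Let
\[
w(\xi)=\phi(\xi)\det\bQ_n\,\1\{\xi\geq\xi_1\},\qquad W=\int w(\xi)\exp(C_0|\xi|)\,d\xi,
\]
where $C_0$ is chosen so that $\phi(\xi)\leq\phi(\xi')\exp(C_0|\xi'|)$ whenever $|\xi-\xi'|\leq2$. For $\xi\in[\xi_0,\xi_0+1]$ and $\xi'\in[\xi_0+1,\xi_0+2]$ we have
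\[
w(\xi)\leq(\xi-\xi_0)\,w(\xi')\exp(C_0|\xi'|).
\]
Integrating over $\xi'$ and then over $\xi$ gives $\int_{\xi_0}^{\xi_0+\eps}w\leq\eps^2W$. The same comparison with $\xi_1$ in place of $\xi_0$, and without the factor $\xi-\xi_0$, gives $\int_{\xi_1}^{\xi_1+\eps}w\leq\eps W$.

Finally, $K_n$ is not changed by recentering. So \eqref{palmeq} shows that $\E W\leq\E\exp(CK_n)$, which is finite and does not depend on $n$.
\end{proof}

Let $X_j=K_j\|G_j\|$. By \eqref{affine} we have $G_j\geq H_j^{-1}$, so $X_j\geq1$. By Lemma \ref{wegner} and H\"older's inequality, the sequence $(X_j)$ is bounded in $L^{7/4}$. Hence
\[
Z=\sum_{j\geq1}j^{-9/8}X_j\in L^{7/4}.
\]

\begin{lemma}\label{decay}
Almost surely, for all $n\geq1$,
\begin{equation}\label{Jbound}
\|J_n\|^2\leq(1+\|\Xi_0\|)\,\|G_n\|\exp(1-n^{7/8}/Z),
\end{equation}
and
\begin{equation}\label{gap}
\sum_{j=1}^n|v_j|^2\leq Zn^{9/8}Q_n(v)\qquad\text{whenever }v_0=0.
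\end{equation}
Moreover, $D_0=\sum_{j\geq1}K_j\|J_j\|^4$ satisfies $\E[D_0^{1/2}/(1+\|\Xi_0\|)]<\infty$.
\end{lemma}

\begin{proof}
We have $H_j^{-1}\geq I/K_j\geq G_j/X_j$. So \eqref{affine} gives
\[
H_j^{-1}G_{j-1}H_j^{-1}\leq(1-1/X_j)G_j.
\]
Since $J_1J_1^T\leq\|H_1^{-1}\|G_1$ and $H_1^{-1}=I-\Xi_0$, induction shows that
\[
J_nJ_n^T\leq(1+\|\Xi_0\|)\prod_{j=2}^n(1-1/X_j)\;G_n.
\]
We have $\sum_{j\leq n}X_j\leq Zn^{9/8}$. By the Cauchy--Schwarz inequality, $\sum_{j\leq n}1/X_j\geq n^{7/8}/Z$. This proves \eqref{Jbound}.

If $v_0=0$ and $j\leq n$, then by \eqref{squares} and the definition of $G_j$,
\[
Q_n(v)\geq Q_j(v)\geq v_j\cdot G_j^{-1}v_j\geq|v_j|^2/X_j.
\]
Multiplying by $X_j$ and summing over $j$ proves \eqref{gap}.

By \eqref{Jbound} and the inequality $\exp(-2x)\leq Cx^{-3/2}$,
\[
\frac{D_0^{1/2}}{1+\|\Xi_0\|}\leq CZ^{3/4}V,\qquad V=\Big(\sum_{j\geq1}j^{-21/16}X_j^2\Big)^{1/2}.
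\]
Subadditivity of $x\mapsto x^{7/8}$ gives
\[
\E V^{7/4}\leq\sum_{j\ge1}j^{-147/128}\,\E X_j^{7/4}<\infty.
\]
Also $Z^{3/4}\in L^{7/3}$. The exponents $7/4$ and $7/3$ are conjugate, so $\E[Z^{3/4}V]<\infty$.
\end{proof}

\section{Regularity of the stationary potential}\label{sec:regular}

We now show that Theorem \ref{onestep} applies in the stationary regime.

\begin{thm}\label{regular}
The solution to \eqref{fixed} is regular.
\end{thm}

Two lemmas will give the Taylor expansion. By Lemma \ref{wegner} and the Borel--Cantelli lemma, a.s. there are $c,C\in(0,\infty)$ such that
\begin{equation}\label{BC}
K_j\leq Cj,\qquad g_j\geq cj^{-2},\qquad j\geq1.
\end{equation}
Fix a realization for which \eqref{BC} and the almost sure statements of Section \ref{sec:affine} hold. Constants in this section may depend on it. Fix $\delta\in(0,1/5]$, and for small $r>0$ let $L=\lfloor r^{-\delta}\rfloor$. Note that $r\leq L^{-5}$.

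\begin{lemma}\label{close}
The following holds for all small $r$. If $|x|\leq r$ and $v$ minimizes $\cE_{2L}$ subject to $v_0=x$, then
\[
|v_j|\leq CLr\quad(0\leq j\leq2L),\qquad |v_{L-1}|+|v_L|\leq r^3.
\]
\end{lemma}

\begin{proof}
Changing only the point $v_0$, we get from \eqref{value} that for all $x'$,
\[
\wt\psi_0(x')\leq\wt\psi_0(x)+\tfrac12|x'|^2-\tfrac12|x|^2-(x'-x)\cdot v_1.
\]
Near 0 we have $\wt\psi_0(y)=O(|y|^2)$. If $v_1\neq0$, the choice $x'=x+rv_1/|v_1|$ shows that $|v_1|\leq Cr$.

For $j\leq2L$, the path $(v_0,\dots,v_j)$ minimizes $\cE_j$. Hence
\[
g_j\,\eta(v_j)\leq\cE_j(0,v_1,\dots,v_j)=\wt\psi_0(x)+\tfrac12|v_1|^2-\tfrac12|x-v_1|^2\leq Cr^2.
\]
By \eqref{BC}, $\dist(v_j,\Z^d)\leq CLr$. The Euler--Lagrange equations are
\begin{equation}\label{jacobi}
v_{j+1}-2v_j+v_{j-1}=M_jv_j,\qquad M_j=\int_0^1\nabla^2F_j(\gamma_j+sv_j)\,ds,
\end{equation}
for $1\leq j<2L$. If $|v_{j-1}|,|v_j|\leq CLr$, they give $|v_{j+1}|\leq C'L^2r<1/2$. So the lattice point nearest to $v_{j+1}$ is 0, and $|v_{j+1}|\le CLr$. The first claim follows by induction.

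Let $Q'$ be the form $Q_{2L}$ with $\nabla^2F_j(\gamma_j)$ replaced by $M_j$, acting on paths that vanish at $0$ and $2L$. These matrices differ by at most $CL^2r\leq CL^{-3}$. So \eqref{gap} implies $\sum_j|w_j|^2\leq CL^{9/8}Q'(w)$ for such paths $w$. Let $\chi$ be a real sequence with $\chi_0=\chi_{2L}=0$. Testing \eqref{jacobi} against $\chi^2v$ gives the usual localization identity
\[
Q'(\chi v)=\sum_{j=1}^{2L}(\chi_j-\chi_{j-1})^2\,v_j\cdot v_{j-1}.
\]

Fix an integer $m$. For $0\leq k\leq m$ let $I_k=\{j:|j-L|\leq L(1-k/(m+1))\}$. For $k<m$, choose $\chi$ equal to 1 on $I_{k+1}$, equal to 0 outside $I_k$ and at its endpoints, and with increments at most $C_m/L$. Then
\[
\sum_{j\in I_{k+1}}|v_j|^2\leq C_mL^{-7/8}\sum_{j\in I_k}|v_j|^2.
\]
After $m$ steps, $|v_{L-1}|^2+|v_L|^2\leq C_mL^{3-7m/8}r^2$. The second claim follows if $m$ is large enough in terms of $\delta$.
\end{proof}

\begin{lemma}\label{taylor}
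There is a polynomial $P$ of degree at most $4$ such that $\wt\psi_0(x)=P(x)+O(|x|^{9/2})$ as $x\to0$.
\end{lemma}

\begin{proof}
For $w\in(\R^d)^{L-1}$ let
\[
U(x,w)=\cE_L(x,w_1,\dots,w_{L-1},0),\qquad f_r(x)=\min\{U(x,w):|w|\leq L^{-3}\}.
\]
The function $U$ is smooth, because it does not involve $\psi_L$. By \eqref{value}, $\wt\psi_0\leq f_r$.

For the opposite bound, let $|x|\leq r$ and take $v$ from Lemma \ref{close}. The vector $w=(v_1,\dots,v_{L-1})$ satisfies $|w|\leq CL^{3/2}r<L^{-3}$. We have $|\wt\psi_L(y)|\leq K_L|y|^2$ for all $y$. Indeed, the upper bound follows from semiconcavity, and the lower bound from $\cE_L(0,\dots,0,y)\geq0$. Thus replacing $v_L$ by 0 changes $\cE_L(v)=\wt\psi_0(x)$ by at most $CLr^6$. Therefore, for small $r$,
\begin{equation}\label{approx}
|\wt\psi_0(x)-f_r(x)|\leq r^5,\qquad |x|\leq r.
\end{equation}

By \eqref{BC}, the derivatives of $U$ of orders 2 to 5 have operator norms at most $CL$. Together with \eqref{gap}, this gives $\nabla_w^2U\geq cL^{-9/8}I$ for $|w|\leq L^{-3}$. Also $|\nabla_wU(x,0)|=|x|$. So for $|x|\leq r$ the minimizer $w(x)$ is unique, and $|w(x)|\leq CL^{9/8}r<L^{-3}$.

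By the implicit function theorem, $w(x)$ is smooth, and $\nabla f_r(x)=x-w_1(x)$. Differentiate the equation $\nabla_wU(x,w(x))=0$ four times. This expresses $\nabla^4w$ as a fixed polynomial in $(\nabla_w^2U)^{-1}$ and the derivatives of $U$ of orders 2 to 5. Hence $\|\nabla^5f_r\|\leq CL^{\alpha}$ on $\{|x|\leq r\}$, where $\alpha$ is an absolute constant.

Now choose $\delta$ with $\alpha\delta\leq1/2$. By \eqref{approx}, the fourth order Taylor polynomial $P^r$ of $f_r$ at 0 satisfies
\[
|\wt\psi_0-P^r|\leq Cr^{9/2}\qquad\text{on }\{|x|\leq r\}.
\]
All norms on polynomials of degree at most 4 are equivalent. So, by scaling, the coefficients of degree $k$ in $P^r-P^{r/2}$ are $O(r^{9/2-k})$. Along $r=2^{-i}$ the polynomials $P^r$ therefore converge to a limit $P$, and $|P-P^r|\leq Cr^{9/2}$ on $\{|x|\leq r\}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
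Lemma \ref{taylor} gives condition (i) of Definition \ref{defreg}. For condition (ii), fix $x\in\R^d$ and use in \eqref{value} the path with $v_j=J_jx$ for $j<n$ and $v_n=0$. By \eqref{squares},
\[
Q_n(v)=x\cdot\Xi_0x+J_nx\cdot H_nJ_nx.
\]
Apply Taylor's formula to each $F_j$ and let $n\to\infty$. Since $\|G_n\|\leq Zn^{9/8}$, the bound \eqref{Jbound} shows that $\|J_n\|$ decays faster than any power of $n$. We obtain
\[
\wt\psi_0(x)\leq\tfrac12x\cdot\Xi_0x+\tfrac16\sum_{j\geq1}\nabla^3F_j(\gamma_j)(J_jx,J_jx,J_jx)+D_0|x|^4.
\]
The series defines a cubic form. Letting $x\to0$, we see that this form dominates the cubic part of $P$. Both are odd, so they are equal. Thus the inequality in condition (ii) holds with $D=D_0$, and the moment bound was proved in Lemma \ref{decay}.
\end{proof}

\section{Application to the adhesion model and Burgers turbulence}\label{sec:appl}

Let $d\geq1$ and let $F$ be a kick in the sense of Definition \ref{kick}. We consider the solution
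\[
u(\cdot,t)=\nabla S_t(\psi+F)
\]
to \eqref{burgers} in two cases.

(A) \emph{Adhesion model.} Here $\psi=0$ and $t>0$ is arbitrary.

(B) \emph{Stationary kicked turbulence.} Here $\psi$ solves \eqref{fixed} and is independent of $F$, and $t\in(0,1]$ is the time since the last kick.

In both cases $S_t(\psi+F)$ is a random potential, so the matrix $\nabla u(x,t)$ exists a.s. at any given $x$. Let $\rho=\det(I-t\nabla u)$. In case (B), this is the density of matter that was uniform at the time of the last kick.

\begin{thm}\label{main}
Fix $x$ and $t$. In each of the cases (A) and (B), the random variables $\rho(x,t)$ and $\dv u(x,t)$ have densities $p_\rho$ and $p_{\dv u}$ such that
\[
\lim_{r\to\infty}r^{7/2}p_\rho(r)=C_1,\qquad \lim_{r\to\infty}r^{7/2}p_{\dv u}(-r)=t^{-5/2}C_2.
\]
Here $C_1,C_2\in(0,\infty)$ are the constants \eqref{constants} for the pair $(t\psi,tF)$.
\end{thm}

\begin{proof}
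By translation invariance we may take $x=0$. The potential $t\psi$ is regular. This is trivial in case (A) and follows from Theorem \ref{regular} in case (B). The function $tF$ is a kick, and $tS_t(\psi+F)=S_1(t\psi+tF)$.

Let $H$ be the matrix of Theorem \ref{onestep} for the pair $(t\psi,tF)$. By Proposition \ref{palm} and Lemma \ref{riccati}, $t\nabla u(0,t)=I-H^{-1}$, a.s. Hence
\[
\rho=\frac1{\det H},\qquad \dv u=\frac{d-\tr H^{-1}}t.
\]
So $p_\rho=p_1$ and $p_{\dv u}(-r)=t\,p_2(d+tr)$, and Theorem \ref{onestep} completes the proof.
\end{proof}

\begin{corol}
In both cases, for $\beta>0$, each of the moments $\E[\rho(x,t)^\beta]$ and $\E\|\nabla u(x,t)\|^\beta$ is finite if and only if $\beta<5/2$.
\end{corol}

\begin{proof}
Use Theorem \ref{main}, the identity $t\nabla u=I-H^{-1}$, and the bounds $d^{-1}\tr H^{-1}\leq\|H^{-1}\|\leq\tr H^{-1}$.
\end{proof}

\end{document}
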